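\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\mathbf n}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\da}{\partial_{s,\theta}^{\alpha}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Singular curves of mean curvature flow]
{Prescribing singular curves of mean curvature flow\\ in $\R^3$ by boundary control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mean convex mean curvature flow in $\R^3$ may become singular along a whole curve. The known examples are lines and circles, whereas Colding and Minicozzi conjectured that any smooth curve can occur. We treat this question, for surfaces with moving boundary, as an exact controllability problem whose target is the singular curve. If the arclength parametrization of an embedded arc extends holomorphically to a large enough disc, we construct embedded mean convex tubes that move by mean curvature in the Euclidean metric and collapse onto the whole arc at a single instant. No smallness is assumed. It follows that every real analytic curve is locally a singular set, and that singular sets are $C^\infty$ dense among all compact embedded arcs.
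\end{abstract}

\maketitle

\textbf{2020 Mathematics Subject Classification:} 53E10, 35K93, 93B05.

\medskip

\textbf{Keywords:} Mean curvature flow; singular set; marriage ring; exact controllability; reachable states; Borel summation; Carleman estimate.

\section{Introduction}

Much is known about the size and the regularity of the singular set of a mean convex mean curvature flow in $\R^3$. It has dimension at most one by White \cite{W}, and it is contained in finitely many Lipschitz curves and a countable set by Colding and Minicozzi \cite{CM}. Further regularity was obtained in \cite{SWX}.

Far less is known about the curves that do occur. A round cylinder collapses onto a line, and a thin torus of revolution, the marriage ring, collapses onto a circle. A conjecture of Colding and Minicozzi, recorded by Sun and Xue, asserts that any smooth curve in $\R^3$ can be the singular set of a mean convex flow. Haslhofer asked which closed curves can occur. Both questions are recalled in the introduction of \cite{Chen}, a paper devoted to finite singular sets.

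The closest results are those of Huang and Zhao \cite{HZ} and of Tsiamis \cite{Ts}. The former construct incomplete non-product flows whose first singular set is a line. The latter realizes arbitrary closed subsets of a linear subspace, after a perturbation of the ambient metric. As far as we know, no curve of nonconstant curvature has been shown to be a curve of cylindrical singularities of a Euclidean flow, even locally. The difficulty is that all the cross sections of a tube must vanish at the same time and at prescribed places. These are infinitely many conditions on the final state of a parabolic equation.

Conditions of this kind are the subject of control theory. Building on \cite{GL,MRR}, Laurent and Rosier \cite{LR} steered a semilinear heat equation on $[-1,1]$ exactly to any small state that is holomorphic on a large enough disc. Their idea is to run the equation backward from the target and to leave the boundary values free. Analyticity of the target yields Gevrey 2 bounds in time, with a radius that the nonlinearity does not spoil. A Borel theorem realizes these data. The equation is then solved along the space variable, which uses up a fixed amount of that radius, and the controls are read off at the two ends.

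We apply this idea with a singular curve as the target. Let $\gamma:[-1,1]\to\R^3$ be parametrized by arclength, and let $(\gamma',\mathbf e_1,\mathbf e_2)$ be an orthonormal frame of Bishop \cite{B}:
\begin{equation}\label{frame}
\mathbf e_i'=-\kappa_i\gamma',\qquad \kappa_i=\langle\gamma'',\mathbf e_i\rangle,\qquad i=1,2.
\end{equation}
With $\T=\R/2\pi\Z$ and $\n(s,\theta)=\cos\theta\,\mathbf e_1(s)+\sin\theta\,\mathbf e_2(s)$, we consider the tubes
\begin{equation}\label{tube}
M_t=\{X(s,\theta,t);\ s\in[-1,1],\ \theta\in\T\},\qquad X=\gamma(s)+r(s,\theta,t)\,\n(s,\theta),
\end{equation}
for $t<0$. They \emph{move by mean curvature} if the normal part of $\p_tX$ is the mean curvature vector $\vec H$. Nothing is imposed on the two boundary curves, which play the role of the controls.

\begin{theorem}\label{main}
For every $K>0$ there is a number $\hat R>2$ with the following property. Let $\gamma:[-1,1]\to\R^3$ be an embedded arc, parametrized by arclength, with $|\gamma''|\le K$. Assume that $\gamma$ extends holomorphically to $\{s\in\C;\ |s|<\hat R\}$. Then there are $T>0$ and a positive function $r\in C^\infty([-1,1]\times\T\times[-T,0))$ such that the surfaces $M_t$ are embedded, have positive mean curvature, and move by mean curvature. Moreover, as $t\to0^-$,
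\begin{equation}\label{asym}
r=\sqrt{-2t}+t\,\langle\gamma'',\n\rangle+O(|t|^{5/4})\quad\text{in }C^5([-1,1]\times\T).
\end{equation}
In particular, the flow is smooth for $t<0$ and its singular set at $t=0$ is exactly $\gamma([-1,1])$. At each interior point of the arc, the tangent flow is a shrinking cylinder of multiplicity one.
\end{theorem}

No bound is required on the holomorphic extension. Its size affects $T$, but not $\hat R$. Let us call an arc \emph{reachable} if, after a dilation, it satisfies the conclusion of Theorem \ref{main}.

\begin{corollary}\label{cor1}
\begin{enumerate}
\item[(i)] Every point of a regular real analytic curve in $\R^3$ is the midpoint of a reachable subarc.
\item[(ii)] A compact embedded arc of any length is reachable if its arclength parametrization is entire.
\item[(iii)] Reachable arcs are $C^\infty$ dense among smooth compact embedded arcs.
\end{enumerate}
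\end{corollary}

Part (ii) applies, for instance, when the curvature and the torsion are polynomials in arclength. For closed curves, a single control acting in an arbitrarily small ball is enough.

\begin{corollary}\label{cor2}
Closed embedded curves with an entire arclength parametrization are $C^\infty$ dense among smooth closed embedded curves, and thus occur in every knot type. Let $\Gamma$ be such a curve and let $\mathcal B$ be an open ball centered on $\Gamma$. Then there is a $C^1$ family $(M_t)_{-T\le t<0}$ of smooth embedded mean convex tori that collapses onto $\Gamma$ as in \eqref{asym} and moves by mean curvature outside $\mathcal B$. Inside $\mathcal B$, its normal velocity is $\vec H+O(e^{-c/|t|})$ for some $c>0$.
\end{corollary}

For flows with boundary, the conjecture therefore holds locally for all analytic curves, and up to an arbitrarily small perturbation for all smooth compact arcs. We do not realize any nonanalytic curve exactly. Nor do we decide whether a closed surface, with no force at all, can collapse onto a curve other than a circle.

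Both steps of the scheme of \cite{LR} need new tools here. Set $\e=\sqrt{-2t}$. The equation linearized at the cylinder has the solutions $\e^{l^2-2}e^{il\theta}$, $l\in\Z$, which resonate with an expansion in powers of $\e$. We therefore apply Borel's cutoff procedure to a series of exponentials $e^{i\xi s}$ instead of a Taylor series. This gives an approximate solution with an error $O(e^{-c/|t|})$, the flatness typical of Gevrey functions of order 2, where $c$ depends only on the radius of analyticity. Next, the equation contains the singular term $\e^{-2}\p_\theta^2$, which is not covered by the Cauchy problem in $s$ studied in \cite{LR}. We solve along $s$ by means of a Carleman estimate, in spaces in which the constant $c$ decreases with $s$.

Several ingredients are classical. The Carleman weight is of the type introduced by Fursikov and Imanuvilov \cite{FI}, and fixed points with frozen coefficients are standard in controllability \cite{FCZ}. Time-dependent exponential weights on Fourier coefficients appear in \cite{FT}, and expansions in complex exponentials go back to Leont'ev. Integrating some modes forward and others backward is the Lyapunov--Perron method, and the conjugation in Lemma \ref{param} is a form of averaging.

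In Section \ref{sec2} we derive the equation of the tube and show that a flat enough error can be removed (Theorem \ref{exact}). In Section \ref{sec3} we construct the approximate solution (Proposition \ref{approx}). Theorem \ref{main} and its corollaries are proved in Section \ref{sec4}. The appendix contains an estimate for a scalar differential equation.

\section{Solving the equation along the axis}\label{sec2}

\subsection{The equation of a thin tube}
We use $t$ and $\e=\sqrt{-2t}$ interchangeably as the time variable, and we sum over repeated indices $i,j\in\{1,2\}$. Set
\[
D=\e\p_\e=-\e^2\p_t,\qquad \p_1=\e\p_s,\qquad \p_2=\p_\theta,
\]
\[
p=\langle\gamma'',\n\rangle=\kappa_1\cos\theta+\kappa_2\sin\theta,\qquad q=\p_\theta p,
\]
so that $\p_\theta q=-p$. Ordinary derivatives in $(s,\theta)$ are denoted by $\da$. We look for $r$ in the form
\begin{equation}\label{ansatz}
r=\e(1+v),\qquad v=-\tfrac12\e p+w.
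\end{equation}
Let
\[
\Pi=(\e p,\ \e q,\ \e^2\p_sp,\ \e^2\p_sq,\ \e^3\p_s^2p),\qquad Z=Z(w)=(w,\p_1w,\p_2w).
\]
The symbol $O_2$ stands for a power series in $(\Pi,Z)$ with universal real coefficients, convergent near the origin, with no constant or linear term.

Put $h=1-\e p(1+v)$ and $\n_\theta=\p_\theta\n$. The vectors
\[
Y_1=\p_sX=h\gamma'+\p_1v\,\n,\qquad Y_2=\e^{-1}\p_\theta X=(1+v)\n_\theta+\p_2v\,\n
\]
span the tangent plane, and
\[
\nu=\n-\frac{\p_1v}{h}\gamma'-\frac{\p_2v}{1+v}\n_\theta
\]
is normal to it. Let $(G^{ij})$ be the inverse of $(\langle Y_i,Y_j\rangle)$. Then
\begin{equation}\label{G}
G^{11}=1+2\e p+O_2,\qquad G^{12}=O_2,\qquad G^{22}=1+\e p-2w+O_2 .
\end{equation}
From \eqref{frame} we get
\begin{align*}
\p_1Y_1&=(\p_1^2v+\e ph)\n+(\p_1h-\e p\,\p_1v)\gamma'+\e qh\,\n_\theta,\\
\p_2Y_1=\p_1Y_2&=\p_1\p_2v\,\n+\p_2h\,\gamma'+\p_1v\,\n_\theta,\\
\p_2Y_2&=(\p_2^2v-1-v)\n+2\p_2v\,\n_\theta .
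\end{align*}
We also have $\e\langle\vec H,\nu\rangle=G^{ij}\langle\p_iY_j,\nu\rangle$ and $\e\p_tX=-(1+v+Dv)\n$. Hence
\[
\cP(w):=\e\langle\vec H-\p_tX,\nu\rangle=Dv+G^{ij}\p_i\p_jv+2v+\e p+O_2 .
\]
Since $(D+\p_2^2+2)(\e p)=2\e p$, this becomes
\begin{equation}\label{P}
\cP(w)=Dw+G^{ij}(\Pi,Z)\p_i\p_jw+F(\Pi,Z),\qquad F=2w-\tfrac12\e^3\p_s^2p+O_2 .
\end{equation}
The tubes move by mean curvature if and only if $\cP(w)=0$. This equation involves the curve only through $\kappa=(\kappa_1,\kappa_2)$.

\subsection{Statement of the solvability result}
A real function $w$ on $[-2,2]\times\T\times\{0<\e\le\e_0\}$ will be called \emph{admissible} if, for every $\alpha$, the functions $\da w$ and $\da Dw$ are continuous and
\begin{equation}\label{adm}
|\da w|\le C_\alpha\e^{3/2},\qquad |\da Dw|\le C_\alpha\e^{1/2}.
\end{equation}

\begin{theorem}\label{exact}
For every $K>0$ there is a number $c_0\ge1$ with the following property. Let $\kappa\in C^\infty([-2,2];\R^2)$ satisfy $|\kappa|\le K$ on $[-1,1]$. Let $w$ be admissible, with
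\begin{equation}\label{flat}
|\da\cP(w)|\le C_\alpha e^{-3c_0/\e^2}\qquad\text{for all }\alpha.
\end{equation}
Then there are $T>0$ and a real function $z$ on $[-1,1]\times\T\times[-T,0)$ such that $w+z$ is smooth, $\cP(w+z)=0$, and
\begin{equation}\label{zest}
\sum_{|\alpha|\le5}|\da z|+\sum_{|\alpha|\le1}|\da Dz|\le Ce^{-1/\e^2}.
\end{equation}
\end{theorem}

It matters that $c_0$ does not depend on the constants $C_\alpha$.

\subsection{A linear existence lemma}
Let $I\subset(-2,2)$ be an open interval, let $0<T_1\le1/2$, and equip $\mathcal O=I\times\T\times(-T_1,0)$ with the measure $ds\,d\theta\,dt$. We consider an operator with real coefficients
\begin{equation}\label{linop}
\mathcal L=D+a^{ij}\p_i\p_j+B^j\p_j+B^0,
\end{equation}
where $a$ is symmetric and, with $B=(B^0,B^1,B^2)$,
\begin{equation}\label{coef}
\tfrac12\mathrm{Id}\le a\le2\,\mathrm{Id},\qquad |\p_ja|\le K_1\e,\qquad |Da|,\ |\p_i\p_ja|,\ |B|,\ |\p_jB|\le K_1 .
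\end{equation}

\begin{lemma}\label{carl}
There is a number $c_0\ge1$, depending only on $K_1$, such that if $e^{2c_0/\e^2}f\in L^2(\mathcal O)$, then $\mathcal Lz=f$ has a distributional solution in $\mathcal O$ with
\[
\|e^{2/\e^2}z\|_{L^2(\mathcal O)}\le\|e^{2c_0/\e^2}f\|_{L^2(\mathcal O)} .
\]
\end{lemma}

\begin{proof}
Let $\nabla_j=\e^{-1}\p_j$ and $A=\nabla_ia^{ij}\nabla_j$. The formal adjoint $Q$ of $\e^{-2}\mathcal L$ satisfies
\[
|Q\varphi-\p_t\varphi-A\varphi|\le C\big(\e^{-1}|\nabla\varphi|+\e^{-2}|\varphi|\big).
\]
For $M,\lambda\ge1$ define
\[
\Theta=-\lambda\,\frac{e^{3M}-e^{Ms}}{|t|},\qquad \beta=\p_s\Theta=\frac{\lambda Me^{Ms}}{|t|}.
\]
In this proof $C$ depends only on $K_1$, and $C_M$ only on $K_1$ and $M$. We have $\p_s\beta=M\beta$ and
\begin{equation}\label{beta}
1\le\e^{-2}\le\frac{C_M}\lambda\beta,\qquad |\p_t\Theta|+|\p_t\beta|\le\frac{C_M}\lambda\beta^2,\qquad |\p_t^2\Theta|\le\frac{C_M}\lambda\beta^3 .
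\end{equation}

Let $\varphi\in C_c^\infty(\mathcal O)$ be real. Set $\zeta=e^\Theta\varphi$ and $\mathcal I=\int(\beta|\nabla\zeta|^2+\beta^3\zeta^2)$. We write $e^\Theta Q\varphi=Q_1+Q_2+Q_3$, with
\[
Q_1=A\zeta+\omega\zeta,\qquad \omega=\beta^2a^{11}-\p_t\Theta,\qquad
Q_2=\p_t\zeta-2\beta a^{1j}\nabla_j\zeta-2M\beta a^{11}\zeta .
\]
Then $|Q_3|\le C_M\e^{-1}(|\nabla\zeta|+\beta|\zeta|)$, so that $\|Q_3\|^2\le C_M\lambda^{-1}\mathcal I$.

We now integrate by parts, using $|\nabla a|\le C$, $|\p_ta|\le C\e^{-2}$, $[\p_t,\nabla_2]=\e^{-2}\nabla_2$ and \eqref{beta}. This gives
\begin{align*}
\int A\zeta\,\p_t\zeta&\ge-C\int\e^{-2}|\nabla\zeta|^2\ge-\frac{C_M}\lambda\mathcal I,\\
-2\int A\zeta\,\beta a^{1j}\nabla_j\zeta&\ge2M\int\beta(a^{1j}\nabla_j\zeta)^2-M\int\beta a^{11}a^{ij}\nabla_i\zeta\nabla_j\zeta-C\mathcal I,\\
-2M\int A\zeta\,\beta a^{11}\zeta&\ge2M\int\beta a^{11}a^{ij}\nabla_i\zeta\nabla_j\zeta-\frac{C_M}\lambda\mathcal I,
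\end{align*}
and
\begin{align*}
\int\omega\zeta\,Q_2&=\int\Big(-\tfrac12\p_t\omega+\nabla_j(\beta a^{1j}\omega)-2M\beta a^{11}\omega\Big)\zeta^2\\
&\ge M\int\beta^3(a^{11})^2\zeta^2-\Big(C+\frac{C_M}\lambda\Big)\mathcal I .
\end{align*}
Adding these four inequalities, we obtain $\int Q_1Q_2\ge(M/4-C-C_M/\lambda)\mathcal I$.

Choose first $M$ and then $\lambda$ so large that $\int Q_1Q_2\ge2\mathcal I$, $\|Q_3\|^2\le\mathcal I$ and $\beta^3\ge\e^{-4}$. Then
\[
\|\e^{-2}e^\Theta\varphi\|\le\mathcal I^{1/2}\le\|Q_1+Q_2\|-\|Q_3\|\le\|e^\Theta Q\varphi\| .
\]
Thus the linear form $e^\Theta Q\varphi\mapsto\int\e^{-2}f\varphi$ is well defined and has norm at most $\|e^{-\Theta}f\|$. The Riesz theorem provides a solution of $\mathcal Lz=f$ with $\|e^{-\Theta}z\|\le\|e^{-\Theta}f\|$. Finally, $2/\e^2\le-\Theta\le2c_0/\e^2$ with $c_0=\lambda e^{3M}$.
\end{proof}

\subsection{Application to the tube equation}
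\begin{proof}[Proof of Theorem \ref{exact}]
Let $c_0$ be given by Lemma \ref{carl} for $K_1=2K+10$. Pick $\delta\in(0,1/3)$ such that $|\kappa|\le K+1$ on $I=(-1-3\delta,1+3\delta)$. For small $T>0$, let
\[
\mathcal O=I\times\T\times(-3T,0),\qquad \mathcal O'=[-1-2\delta,1+2\delta]\times\T\times[-2T,0).
\]
Let $\eta=\eta_0(s)\eta_1(t/T)$ be a smooth cutoff that vanishes outside $\mathcal O'$ and equals $1$ for $|s|\le1+\delta$, $t\ge-T$. The constants below do not depend on $T$.

Let $\mathcal C$ be the set of real functions $\bar z$ on $\mathcal O'$ whose weak derivatives satisfy
\[
|\da\bar z|\le\e^2\quad(|\alpha|\le5),\qquad |\da D\bar z|\le\e^2\quad(|\alpha|\le1).
\]
This set is convex. It is compact for the locally uniform convergence of $\bar z$, $\p_s\bar z$ and $\p_\theta\bar z$. For $\bar z\in\mathcal C$, let $\mathcal L_{\bar z}$ be the operator \eqref{linop} on $\mathcal O$ with
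\begin{align*}
a^{ij}&=G^{ij}\big(\Pi,Z(w+\eta\bar z)\big),\\
B&=\int_0^1\big(\p_i\p_jw\;\p_ZG^{ij}+\p_ZF\big)\big(\Pi,Z(w+\vartheta\eta\bar z)\big)\,d\vartheta .
\end{align*}
Where $\eta=1$, we have $\mathcal L_{\bar z}\bar z=\cP(w+\bar z)-\cP(w)$. By \eqref{G}, \eqref{P} and \eqref{adm},
\[
a=\mathrm{Id}+\e p\,\mathrm{diag}(2,1)+O(\e^{3/2}),\qquad B=(2,0,0)+O(\e),\qquad Da=O(\e^{1/2}),
\]
uniformly on $\mathcal C$. The first two expansions hold with four derivatives in $(s,\theta)$. If $T$ is small, \eqref{coef} is therefore satisfied, and $\|e^{2c_0/\e^2}\cP(w)\|_{L^2(\mathcal O)}\le1$.

Let $\mathcal F(\bar z)$ be the set of restrictions to $\mathcal O'$ of the real solutions of
\begin{equation}\label{frozen}
\mathcal L_{\bar z}z=-\cP(w)\ \text{ in }\mathcal O,\qquad \|e^{2/\e^2}z\|_{L^2(\mathcal O)}\le1 .
\end{equation}
This set is convex, and it is nonempty by Lemma \ref{carl}.

We claim that its elements satisfy \eqref{zest} on $\mathcal O'$. Fix a point of $\mathcal O'$ with coordinates $s_*$ and $\e_*$, and use the variables $s'=(s-s_*)/\e_*$, $\theta$ and $t'=-\log(\e/\e_*)$. The cylinder $|s'|\le1$, $\e_*\le\e\le\frac65\e_*$ lies in $\mathcal O$ and has a fixed size in these variables. On it, the equation is uniformly parabolic, the leading coefficients are Lipschitz, and all the coefficients have four bounded space derivatives. The $L^2$ norm of $z$ on the cylinder is $O(e^{-4/(3\e_*^2)})$, and so are the right-hand side and its space derivatives.

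By Friedrichs' mollification in the space variables, $z$ is locally a solution of finite energy. We apply the interior $W^{2,1}_m$ estimates \cite[Chapter IV]{LSU}, with $m>4$, to $z$ and to its space derivatives up to order four. By Sobolev embedding, they bound five space derivatives of $z$ pointwise, and the equation then bounds $\da Dz$ for $|\alpha|\le1$. Returning to the variable $s$ costs only a power of $\e_*$. This proves the claim. In particular, $\mathcal F(\bar z)\subset\mathcal C$ if $T$ is small.

The graph of $\mathcal F$ is closed. Indeed, if $\bar z_n\to\bar z$ in $\mathcal C$, then four space derivatives converge locally uniformly, by interpolation. So do the coefficients of the adjoint of $\mathcal L_{\bar z_n}$, and we may pass to a weak limit in \eqref{frozen}.

By the Kakutani--Fan--Glicksberg theorem \cite{Gl}, a correspondence with closed graph and nonempty convex values, from a compact convex subset of a Hausdorff locally convex space to itself, has a fixed point. Let $z\in\mathcal F(z)$. Then $\cP(w+z)=0$ for $|s|<1+\delta$ and $-T<t<0$. This is a quasilinear parabolic equation with smooth structure, so $w+z$ is smooth there by the interior Schauder estimates. It remains to replace $T$ by $T/2$.
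\end{proof}

\section{From analyticity in space to flatness in time}\label{sec3}

We now produce admissible functions satisfying \eqref{flat}. Let $\cZ$ be a countable subgroup of $\C\times\Z$ that is stable under $k=(\xi,l)\mapsto k^*=(-\bar\xi,-l)$. We write $|k|=|\xi|+|l|$ and $e_k=e^{i\xi s+il\theta}$. Given $\rho\ge1$, we assume that, on $[-2,2]\times\T$,
\begin{equation}\label{H}
p=\sum_{k\in\cZ,\ |l|=1}p_ke_k,\qquad p_{k^*}=\overline{p_k},\qquad \sum_k|p_k|e^{(\rho+4)|\xi|}<\infty .
\end{equation}

\begin{proposition}\label{approx}
If \eqref{H} holds, there are $\e_0>0$ and an admissible function $w=\sum_{k\in\cZ}w_k(\e)e_k$ such that
\[
|\da\cP(w)|\le C_\alpha\exp\Big(-\frac{3\rho^2}{16\e^2}\Big)\qquad\text{for all }\alpha .
\]
\end{proposition}

The exponent does not depend on the value of the sum in \eqref{H}. Let us first check that this assumption follows from analyticity.

\begin{lemma}\label{expo}
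If $\kappa$ extends holomorphically to the square $|\mathrm{Re}\,s|,|\mathrm{Im}\,s|<\rho+5$, then \eqref{H} holds with $\cZ=(\Z+i\Z)\times\Z$.
\end{lemma}

\begin{proof}
The map $s\mapsto(e^{is},e^{-s})$ is a proper injective immersion of the square into the product of annuli $\{\zeta\in\C^2;\ |\log|\zeta_j||<\rho+5,\ j=1,2\}$. By Cartan's Theorem B, a holomorphic function on a closed submanifold of a Stein manifold extends to the whole manifold \cite[Chapter VII]{Ho}. Expanding an extension of $\kappa$ in a Laurent series, we get
\[
\kappa(s)=\sum_{\xi\in\Z+i\Z}c_\xi e^{i\xi s},\qquad \sum_\xi|c_\xi|e^{(\rho+4)|\xi|}<\infty .
\]
As $\kappa$ is real on the real axis, we may replace $c_\xi$ by $\frac12(c_\xi+\overline{c_{-\bar\xi}})$. Since $p=\kappa_1\cos\theta+\kappa_2\sin\theta$, this gives \eqref{H}.
\end{proof}

In the rest of this section, constants may depend on $\rho$ and $p$, but not on $k$ or on $\e_0\in(0,1]$. Define
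\[
\Psi(\xi,\e)=\begin{cases}\rho|\xi|-\e^2|\xi|^2&\text{if }\e^2|\xi|\le\rho/2,\\ \rho^2/(4\e^2)&\text{otherwise,}\end{cases}
\qquad \Omega_k(\e)=e^{\Psi(\xi,\e)+3|\xi|+|l|}.
\]
As a function of $|\xi|$, $\Psi$ is concave and nondecreasing, and it vanishes at $0$. Hence $\Omega_{k+k'}\le\Omega_k\Omega_{k'}$.

For $d\ge0$, let $\cX_d$ be the Banach space of formal series $f=\sum_kf_k(\e)e_k$, with $f_k\in C((0,\e_0])$, such that
\[
\|f\|_d:=\sum_k\ \sup_{0<\e\le\e_0}\e^{-d}\,\Omega_k(\e)|f_k(\e)|<\infty .
\]
We multiply series by the rule $e_ke_{k'}=e_{k+k'}$ and differentiate them termwise. Then
\begin{equation}\label{alg}
\|fg\|_{d+d'}\le\|f\|_d\|g\|_{d'},\qquad \|f\|_d\le\e_0^{d'}\|f\|_{d+d'} .
\end{equation}
In particular, $\cX_0$ is a unital Banach algebra. By \eqref{H}, it contains $p$, $q$ and their derivatives, with norms bounded independently of $\e_0$.

On $\mathcal D=\{(s,\theta)\in\C^2;\ |s|<3,\ |\mathrm{Im}\,\theta|<1\}$ we have
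\begin{equation}\label{eval}
|e_k|\le\Omega_ke^{-\Psi}.
\end{equation}
So the sum of a series $f\in\cX_d$ is holomorphic on $\mathcal D$ and bounded by $\e^d\|f\|_d$. Summation respects products and derivatives, and we do not need it to be injective. We call $f$ \emph{real} if $f_{k^*}=\overline{f_k}$. Its sum is then real for real $(s,\theta)$.

By \eqref{G} and \eqref{P},
\begin{equation}\label{split}
\cP(w)=(L+V)w+\mathcal N(w),
\end{equation}
where
\[
L=D+2+\p_1^2+\p_2^2,\qquad V=\e p\,(2\p_1^2+\p_2^2),\qquad \mathcal N(w)=N^{ij}\p_i\p_jw+N^0,
\]
and
\begin{equation}\label{N}
N^{11}=O_2,\quad N^{12}=N^{21}=O_2,\quad N^{22}=-2w+O_2,\quad N^0=-\tfrac12\e^3\p_s^2p+O_2 .
\end{equation}
The operator $L$ acts on the coefficient of $e_k$ as $L_k=D+2-l^2-\e^2\xi^2$. We invert it only on the interval
\[
I_k=\{\e\in(0,\e_0];\ \e^2|\xi|\le\rho/2\}.
\]
Set
\[
b(\xi)=2|\xi|^2-\mathrm{Re}\,\xi^2,\qquad \mu_k=\tfrac72-l^2+\e^2b(\xi),\qquad \sigma_k=1+|l|+\e|\xi| .
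\]
Note that $|\xi|^2\le b(\xi)\le3|\xi|^2$. On $I_k$ we have $\e^2|\xi|^2\le\rho\e^{-1}\sigma_k$ and $l^2\le|\mu_k|+3\e^2|\xi|^2+4$, whence
\begin{equation}\label{loss}
\sigma_k^2\le C\e^{-1}(\sigma_k+|\mu_k|).
\end{equation}
The next lemma is proved in the appendix.

\begin{lemma}\label{ode}
There are linear maps $f_k\mapsto\tilde u_k\in C^1(I_k)$ such that $L_k\tilde u_k=f_k$ on $I_k$ and
\[
\sup_{I_k}\ (\sigma_k+|\mu_k|)\,\e^{-3/2}\Omega_k|\tilde u_k|\le C\sup_{I_k}\ \e^{-3/2}\Omega_k|f_k|
\]
for every continuous $f_k$ for which the right-hand side is finite. The maps for $k$ and $k^*$ are complex conjugate.
\end{lemma}

By \eqref{loss}, second derivatives cost a factor $\e^{-1}$. The term $V$ is therefore bounded relative to $L$, but it is not small. Treating it as a perturbation would force the curvature to be small in the complex domain. We remove it instead by a conjugation, using the fact that $p$ has mean zero in $\theta$.

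\begin{lemma}\label{param}
There are linear maps $\mathcal W,\mathcal K,\mathcal E$ from $\cX_{3/2}$ to itself, preserving real series, such that $w=\mathcal Wg$ satisfies
\[
(L+V)w=g+\mathcal Kg+\mathcal Eg
\]
and
\begin{gather}
\|Z(w)\|_{3/2}+\|\p_i\p_jw\|_{1/2}+\|Dw\|_{1/2}\le C\|g\|_{3/2},\label{W}\\
\|\mathcal Kg\|_{3/2}\le C\e_0\|g\|_{3/2},\label{K}\\
|\mathcal Eg|\le Ce^{-3\rho^2/(16\e^2)}\|g\|_{3/2}\quad\text{on }\mathcal D.\label{E}
\end{gather}
\end{lemma}

\begin{proof}
Fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $(-\infty,1/4]$ and $\chi=0$ on $[1/2,\infty)$.

\medskip\noindent{\sc Step 1. The conjugating operators.}
For $(x,y)\in\C\times\R$, let
\[
m(x,y)=\chi\Big(\frac{|x|}{2\rho}\Big)\,\frac{iy\,(2x^2+b(x))}{y^2+b(x)},\qquad m(0,0)=0 .
\]
The fraction is homogeneous of degree one, smooth away from the origin, and bounded by $3\min(|x|,|y|)$. Hence $m$ is bounded and Lipschitz. For $|x|\le\rho/2$ and $(x,y)\ne(0,0)$,
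\begin{equation}\label{cancel}
2x^2+y^2+2iy\,m(x,y)=\big(y^2-b(x)\big)\,\frac{y^2-2x^2}{y^2+b(x)},
\end{equation}
and the last fraction has modulus at most $2$. The functions $m_k(\e)=m(\e^2\xi,\e l)$ are smooth. They satisfy $m_{k^*}=\overline{m_k}$ and
\begin{equation}\label{mk}
|m_k|\le C,\qquad |m_k|+|Dm_k|\le C\e\sigma_k,\qquad |m_{k+k'}-m_k|\le C\e|k'| .
\end{equation}
The elements $e^{\pm m_kq}$ are bounded in $\cX_0$, uniformly in $k$. Since $\|f\|_d=\sum_k\|f_ke_k\|_d$, the operators
\[
\mathcal U_\pm f=\sum_kf_k\,e^{\pm m_kq}\,e_k
\]
are bounded on each $\cX_d$.

Write $e^{-m_kq}=\sum_{k'}c_{k,k'}e_{k'}$. Inserting the submultiplicative weight $1+|k'|$ in $\|\cdot\|_0$ gives another algebra norm, for which $q$ is bounded. Hence $\sum_{k'}|k'|\,\|c_{k,k'}e_{k'}\|_0\le C$. On the other hand,
\[
(\mathcal U_+\mathcal U_--1)(g_ke_k)=g_ke_k\sum_{k'}c_{k,k'}e_{k'}\big(e^{m_{k+k'}q}-e^{m_kq}\big),
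\]
and by \eqref{mk} the last bracket has norm at most $C\e_0|k'|$ in $\cX_0$. Therefore
\begin{equation}\label{UU}
\|\mathcal U_+\mathcal U_-g-g\|_{3/2}\le C\e_0\|g\|_{3/2}.
\end{equation}

\medskip\noindent{\sc Step 2. Borel summation.}
Let $f=\mathcal U_-g$, and let $\tilde u_k$ be given by Lemma \ref{ode}. Put $\chi_k=\chi(\e^2|\xi|/\rho)$ and $u_k=\chi_k\tilde u_k$, extended by zero outside $I_k$. Then $u=\sum_ku_ke_k$ satisfies
\[
Lu=f+f',\qquad f'_k=(\chi_k-1)f_k+(D\chi_k)\tilde u_k,
\]
and
\begin{equation}\label{uest}
\sum_k\|(\sigma_k+|\mu_k|)u_ke_k\|_{3/2}+\|f'\|_{3/2}\le C\|g\|_{3/2}.
\end{equation}
We define $\mathcal Wg=\mathcal U_+u$ and $\mathcal Eg=\mathcal U_+f'$.

The coefficient $f'_k$ vanishes unless $\e^2|\xi|\ge\rho/4$, and in that case $\Psi\ge3\rho^2/(16\e^2)$. Together with \eqref{eval}, this gives \eqref{E}.

Each derivative $\p_j$ of $e^{m_kq}e_k$ costs at most a factor $C\sigma_k$, and so does the derivative $D$. Also $|Du_k|\le|f_k+f'_k|+C\sigma_k^2|u_k|$. Thus \eqref{W} follows from \eqref{uest} and \eqref{loss}. The same bounds justify differentiating the series termwise.

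\medskip\noindent{\sc Step 3. Cancellation of $V$.}
Let $\Phi_k=e^{m_kq}e_k$. In this step, $O(\phi)$ denotes a finite sum of products of a bounded element of $\cX_0$ by a scalar function of $\e$ that is bounded by $\phi$ on $I_k$. Using $\p_1q=\e\p_sq$, $\p_2q=-p$ and \eqref{mk}, we find
\begin{gather*}
D\Phi_k=O(\e\sigma_k)\Phi_k,\qquad \p_1^2\Phi_k=\big(-\e^2\xi^2+O(\e\sigma_k)\big)\Phi_k,\\
\p_2^2\Phi_k=\big(-l^2-2il\,m_kp+O(\e\sigma_k)\big)\Phi_k .
\end{gather*}
With $x=\e^2\xi$ and $y=\e l$, it follows that
\[
(L+V)(u_k\Phi_k)=(L_ku_k)\Phi_k+\Big(-\frac p\e\big(2x^2+y^2+2iy\,m_k\big)+O(\e\sigma_k)\Big)u_k\Phi_k .
\]
Now $y^2-b(x)=\e^2(\frac72-\mu_k)$. By \eqref{cancel}, the large bracket is $O\big(\e(\sigma_k+|\mu_k|)\big)$. Summing over $k$ and using \eqref{uest}, we obtain
\[
\|(L+V)\mathcal U_+u-\mathcal U_+Lu\|_{3/2}\le C\e_0\|g\|_{3/2}.
\]
Since $\mathcal U_+Lu=\mathcal U_+\mathcal U_-g+\mathcal Eg$, this and \eqref{UU} give \eqref{K} for $\mathcal K=(L+V)\mathcal W-1-\mathcal E$.
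\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $g$ and $g'$ be real elements of the closed unit ball of $\cX_{3/2}$, and let $w=\mathcal Wg$ and $w'=\mathcal Wg'$. By \eqref{W}, we have $\|(\Pi,Z(w))\|_1\le C$, and hence $\|(\Pi,Z(w))\|_0\le C\e_0$. For small $\e_0$, we may thus substitute $(\Pi,Z(w))$ in each series $S$ of type $O_2$ that occurs in \eqref{N}. By \eqref{alg},
\[
\|S(\Pi,Z(w))\|_2\le C,\qquad \|S(\Pi,Z(w))-S(\Pi,Z(w'))\|_2\le C\|g-g'\|_{3/2}.
\]
Hence $N^{ij}$ and $N^0$ are bounded Lipschitz functions of $g$, with values in $\cX_{3/2}$ and $\cX_2$ respectively. Using \eqref{W} and \eqref{alg} again, we get
\[
\|\mathcal N(w)\|_2\le C,\qquad \|\mathcal N(w)-\mathcal N(w')\|_2\le C\|g-g'\|_{3/2}.
\]
Recall that $\|\cdot\|_{3/2}\le\e_0^{1/2}\|\cdot\|_2$. For small $\e_0$, the map
\[
g\longmapsto-\mathcal Kg-\mathcal N(\mathcal Wg)
\]
is therefore a contraction of the real unit ball of $\cX_{3/2}$.

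Let $g$ be its fixed point and $w=\mathcal Wg$. By \eqref{split}, $\cP(w)=\mathcal Eg$. On $\mathcal D$ we have $|w|\le C\e^{3/2}$, $|Dw|\le C\e^{1/2}$ and \eqref{E}. Cauchy's inequalities give the required bounds for all derivatives on $[-2,2]\times\T$.
\end{proof}

\section{Proofs of the main results}\label{sec4}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c_0=c_0(K)$ be given by Theorem \ref{exact}, and set
\[
\rho=4\sqrt{c_0},\qquad \hat R=\sqrt2\,(\rho+5).
\]
The system \eqref{frame} is linear in $\mathbf e_i$, with coefficients holomorphic for $|s|<\hat R$. So the frame and $\kappa$ extend holomorphically to this disc, which contains the square of Lemma \ref{expo}. Since $3\rho^2/16=3c_0$, Proposition \ref{approx} gives an admissible function $w$ satisfying \eqref{flat}.

Let $z$ be given by Theorem \ref{exact}, and define $r$ by \eqref{ansatz} with $w+z$ in place of $w$. Then $r$ is smooth and the tubes move by mean curvature. The expansion \eqref{asym} follows from \eqref{adm} and \eqref{zest}. If $T$ is small, $M_t$ is a positive radial graph in a tubular neighborhood of the arc, so it is embedded. Moreover $\e\langle\vec H,\nu\rangle=-1+O(\e)$, so its mean curvature is positive.

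As $t\to0^-$, the surfaces converge to $\gamma([-1,1])$ in the Hausdorff distance, and their mean curvature tends to infinity uniformly. Hence the singular set is the whole arc. By \eqref{asym}, the parabolic dilations about $(\gamma(s_0),0)$, $|s_0|<1$, converge with multiplicity one to the cylinder of radius $\sqrt{-2t}$ and axis $\R\gamma'(s_0)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(i) The arclength parametrization is holomorphic near the given point $s_0$. For small $\delta$, the arc $s\mapsto\delta^{-1}\gamma(s_0+\delta s)$, $|s|\le1$, is embedded, has curvature at most $1$, and extends holomorphically to $|s|<\hat R(1)$.

(ii) Dilate the arc so that it has length $2$, and apply Theorem \ref{main}.

(iii) Let $\gamma$ be a smooth embedded arc of unit speed. The image of $\gamma'$ has measure zero in the sphere, so it misses a pair of antipodal points. In suitable coordinates,
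\begin{equation}\label{angles}
\gamma'=(\cos\vartheta\cos\varphi,\ \sin\vartheta\cos\varphi,\ \sin\varphi),
\end{equation}
with smooth functions $\vartheta,\varphi$ and $|\varphi|<\pi/2$. Approximate $\vartheta$ and $\varphi$ by polynomials in the $C^\infty$ topology, and integrate \eqref{angles}. We obtain entire arcs of unit speed that converge to $\gamma$. They are eventually embedded, and (ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We normalize the length to be $2$. For a smooth closed curve, \eqref{angles} holds with $\varphi$ and $\vartheta-\pi js$ both $2$-periodic, for some $j\in\Z$.

The map $(\vartheta,\varphi)\mapsto\int_{-1}^1\gamma'\,ds\in\R^3$ has a surjective differential. Indeed, a nonzero vector orthogonal to its range would be parallel to $\gamma'(s)$ for all $s$, which is impossible for a closed curve. By density, the differential is invertible on some three-dimensional space of pairs of trigonometric polynomials. Approximate $\varphi$ and $\vartheta-\pi js$ by trigonometric polynomials. By the implicit function theorem, a small correction in that space restores the condition $\int_{-1}^1\gamma'\,ds=0$. This proves the density statement.

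Now let $\gamma$ be entire and $2$-periodic, and let $\mathcal B$ be centered at $\gamma(1)=\gamma(-1)$. After one period, the frame returns rotated by a fixed angle. So there is $\theta_0\in\R$ with $\n(s+2,\theta+2\theta_0)=\n(s,\theta)$. The function $p$ has the same invariance, and it is entire. Its Fourier expansion therefore satisfies \eqref{H} for every $\rho$, with
\[
\cZ=\{(\xi,l)\in\R\times\Z;\ \xi+\theta_0l\in\pi\Z\}.
\]
Take $K=\max_{[-1,1]}|\gamma''|$ and $\rho=4\sqrt{c_0(K)}$. The function $w$ of Proposition \ref{approx} has its frequencies in $\cZ$. It thus has the same invariance and defines closed tubes.

Let $z$ be given by Theorem \ref{exact}. Let $\eta\in C_c^\infty(-1,1)$ equal $1$ on a neighborhood of $\{s\in[-1,1];\ \gamma(s)\notin\mathcal B\}$. For small $|t|$, the function $w+\eta z$ defines embedded mean convex tori satisfying \eqref{asym}, and $\cP(w+\eta z)=0$ at their points outside $\mathcal B$. At all points, $\cP(w+\eta z)=O(e^{-1/\e^2})$ by \eqref{flat} and \eqref{zest}. Since $\cP=\e\langle\vec H-\p_tX,\nu\rangle$, this is the stated bound on the normal velocity.
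\end{proof}

\section*{Appendix: proof of Lemma \ref{ode}}

We use the variable $\tau=\log\e\in(-\infty,\tau_1]$, where $e^{\tau_1}=\max I_k$. Set $U=\e^{-3/2}\Omega_k\tilde u_k$ and $\tilde f=\e^{-3/2}\Omega_kf_k$. Since $D\log\Omega_k=-2\e^2|\xi|^2$ on $I_k$, the equation becomes
\[
U'+(\mu-i\e^2\,\mathrm{Im}\,\xi^2)U=\tilde f,\qquad \mu=\mu_k=be^{2\tau}-\omega,
\]
where $b=b(\xi)$ and $\omega=l^2-\frac72$. Note that $|\omega|\ge\frac12$ and $\sigma_k^2\le C(|\omega|+be^{2\tau})$.

The function $\mu$ is nondecreasing. Let $\tau_0=-\infty$ if $\mu>0$ on $(-\infty,\tau_1]$, let $\tau_0=\tau_1$ if $\mu<0$ there, and otherwise let $\tau_0$ be the zero of $\mu$. We define $U$ by Duhamel's formula, starting from the value $0$ at $\tau_0$. This choice is linear in $\tilde f$, and $\tau_0$ is the same for $k$ and $k^*$. It gives $|U(\tau)|\le J(\tau)\sup|\tilde f|$, where
\[
J(\tau)=\left|\int_{\tau_0}^\tau\exp\Big(-\Big|\int_{\tau'}^\tau\mu\Big|\Big)\,d\tau'\right| .
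\]
We must show that $(\sigma_k+|\mu|)J\le C$.

\medskip\noindent{\sc Case 1: $\omega<0$.}
Here $\mu\ge\frac12$ everywhere, and $\mu\ge e^{-2}\mu(\tau)$ on $[\tau-1,\tau]$. Hence $J\le e^2/\mu+2\exp(-e^{-2}\mu)\le C/\mu$. Also $\sigma_k\le C\mu^{1/2}\le C'\mu$.

\medskip\noindent{\sc Case 2: $\omega>0$ and $b=0$.}
Then $|\mu|=\omega$, $J\le1/\omega$ and $\sigma_k\le C\omega$.

\medskip\noindent{\sc Case 3: $\omega>0$ and $b>0$.}
Write $\mu=\omega(e^{2(\tau-\tau_*)}-1)$ with $\tau_*\in\R$, and let $\delta=|\tau-\tau_*|$. Replacing $\tau_0$ by $\tau_*$ can only increase $J$. In particular, $J\le\delta$.

We claim that $|\mu|J\le C$. If $\tau<\tau_*$, the function $|\mu|$ is concave on $[\tau,\tau_*]$. So $\int_\tau^{\tau'}|\mu|\ge\frac12|\mu(\tau)|(\tau'-\tau)$ on that interval, and $J\le2/|\mu|$.

If $\tau>\tau_*$, put $\delta_1=\frac12\min(\delta,1)$. The concavity of $x\mapsto1-e^{-2x}$ gives $\mu\ge\mu(\tau)/(2e)$ on $[\tau-\delta_1,\tau]$. Therefore
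\[
J\le\frac{2e}\mu+\delta\exp\Big(-\frac{\mu\delta_1}{2e}\Big)\le\frac C\mu ,
\]
where for $\delta>1$ we used $\delta\le\mu$. This proves the claim.

Finally, $\sigma_k^2\le C(2\omega+|\mu|)$. If $|\mu|\ge\frac12\sqrt\omega$, then $\sigma_k\le C|\mu|$ and the claim suffices. If $|\mu|<\frac12\sqrt\omega$, then $\sigma_k\le C\sqrt\omega$ and
\[
|e^{2(\tau-\tau_*)}-1|<\frac1{2\sqrt\omega}\le\frac1{\sqrt2}.
\]
This yields $J\le\delta\le C/\sqrt\omega$, and so $\sigma_kJ\le C$. \qed

\end{document}
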